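\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The nodal set of Allen--Cahn solutions]{The size of the nodal set of solutions to the Allen--Cahn equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We estimate the measure of the nodal set of solutions to
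$$
\eps^2\Delta u=W'(u)\quad\text{in }M,
$$
where $M$ is a closed Riemannian manifold of dimension $n$ and $W$ is a double-well potential.
If the metric and the potential are real-analytic, we prove that the $(n-1)$-dimensional measure of the nodal set of every nonconstant solution is comparable to its energy, with constants independent of $\eps$ and of the solution. This is the counterpart of Yau's nodal conjecture for the Allen--Cahn equation. No bound on the energy or on the Morse index is assumed, and the lower estimate holds for smooth data.

The upper estimate follows from an extension of the Donnelly--Fefferman theorem to bounded solutions of analytic equations $-\eps^2\Delta u=f(x,u)$. Its proof combines a three-ball inequality, with optimal dependence on $\eps$, and a holomorphic extension to balls whose radius increases as the solution becomes small.
\end{abstract}

\maketitle
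\tableofcontents

\section{Introduction}
Estimating the zero set of a solution to an elliptic equation is a classical problem, whose best known instance is Yau's conjecture \cite{Yau}. It predicts that on a closed $n$-dimensional Riemannian manifold the eigenfunctions $-\Delta\varphi=\lambda\varphi$ satisfy
\begin{equation}\label{yau}
C^{-1}\sqrt\lambda\leq \HH^{n-1}(\{\varphi=0\})\leq C\sqrt\lambda .
\end{equation}
Donnelly and Fefferman \cite{DF} proved \eqref{yau} for real-analytic metrics. Lin \cite{Lin} gave a local form of the upper bound, and Jin \cite{Jin} treated semiclassical Schr\"odinger operators with a fixed analytic potential. For smooth metrics, after the work of Hardt and Simon \cite{HS}, Logunov obtained a polynomial upper bound \cite{Log1} and the sharp lower bound \cite{Log2}. According to recent preprints, the upper bound in \eqref{yau} holds on smooth surfaces \cite{OA1} but fails for some smooth metrics in dimensions three and four \cite{OA2}. The analytic category is thus the natural setting for a sharp upper bound in every dimension.

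Much less is known for nonlinear equations. The model case is the Allen--Cahn equation
\begin{equation}\label{AC}
\eps^2\Delta u=W'(u),\qquad u\colon M\to[-1,1],
\end{equation}
whose solutions are critical points of the energy
$$
E_\eps(u)=\int_M\frac{\eps}{2}|\nabla u|^2+\frac{W(u)}{\eps}.
$$
Here $W$ is smooth in a neighbourhood of $[-1,1]$ and
\begin{equation}\label{W}
\begin{gathered}
W(\pm1)=W'(\pm1)=0,\qquad W''(\pm1)>0>W''(0),\\
sW'(s)<0\quad\text{for }0<|s|<1.
\end{gathered}
\end{equation}
The standard example is $W(s)=(1-s^2)^2/4$, for which the bound $|u|\le1$ is automatic on a closed manifold.

Equation \eqref{AC} has two limiting regimes. When $\eps\to0$ with bounded energy, the energy concentrates on a generalized minimal hypersurface and converges to a multiple of its area, counted with multiplicity \cite{HT,GG}. At the other end, solutions bifurcate from $u=0$ when $|W''(0)|\eps^{-2}$ crosses an eigenvalue $\lambda$ of $-\Delta$. These are close to small multiples of eigenfunctions, and their energy is comparable to $1/\eps$, that is, to $\sqrt\lambda$. Gaspar and Guaraco list the size of the nodal set among the open questions on \eqref{AC} in \cite[Section 1]{GG}. In view of the two regimes, we give their question the following precise form: \emph{is the measure of the nodal set comparable to the energy, uniformly in $\eps$ and in the solution?}

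The coarea formula gives
$$
\int_{-1}^1\sqrt{2W(t)}\,\HH^{n-1}(\{u=t\})\,\mathrm{d}t\le E_\eps(u),
$$
but it says nothing about a prescribed level. The linear theory does not answer the question either. Indeed, $u$ solves a Schr\"odinger equation with potential $\eps^{-2}W'(u)/u$, which varies by its full size over distances of order $\eps$. For bounded potentials of this size, the general estimate for the doubling exponent is of order $\eps^{-4/3}$, see \cite{BK,Mes}. Kukavica studied the level sets of solutions to the Ginzburg--Landau equation in \cite{Ku1}, and found the sharp bound for their order of vanishing in \cite{Ku2}. Even a doubling exponent of order $1/\eps$, however, is not enough. The potential is uniformly analytic only on balls of radius comparable to $\eps$, and summing the estimate of \cite{Lin} over such balls gives $C\eps^{-2}$, whereas $E_\eps(u)\le C\eps^{-1}$. On surfaces, the nodal length for bounded real potentials is the subject of the recent preprint \cite{Surf}. To our knowledge, the upper bound by a fixed multiple of the energy was not known in any dimension $n\ge2$, nor was its consequence $\HH^{n-1}(\{u=0\})\le C/\eps$ for $n\geq3$.

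The aim of this paper is to answer the question affirmatively for analytic data, in every dimension and for all solutions.

\medskip
\noindent\textbf{Statements of the main results.} All manifolds are connected, without boundary and of dimension $n\ge2$. Solutions are real-valued and classical.

\begin{theorem}\label{main}
Let $(M,g)$ be a closed real-analytic Riemannian manifold and let $W$ be a real-analytic potential satisfying \eqref{W}. There is $C=C(M,g,W)$ such that, for every $\eps\in(0,1]$ and every nonconstant solution $u$ of \eqref{AC},
\begin{equation}\label{main.eq}
C^{-1}E_\eps(u)\le \HH^{n-1}(\{u=0\})\le C E_\eps(u).
\end{equation}
The first inequality also holds if $(M,g)$ and $W$ are only smooth.
\end{theorem}

This applies in particular to the solutions constructed in \cite{GG} at the $p$-parameter min-max levels $c_\eps(p)$. Their nodal sets have the size that \eqref{yau} and Weyl's law give for the $p$-th eigenfunction.

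\begin{corollary}\label{minmax}
Let $(M,g)$ be closed and real-analytic, and $W(s)=(1-s^2)^2/4$. There is $C=C(M,g)$ such that, for every $p\geq1$ and all $\eps$ small enough depending on $p$, every solution with $E_\eps(u)=c_\eps(p)$ satisfies
$$
C^{-1}p^{1/n}\le\HH^{n-1}(\{u=0\})\le Cp^{1/n}.
$$
\end{corollary}

The upper bound does not depend on the double-well structure. Let $\Omega$ be a connected, relatively compact open subset of a Riemannian manifold $M$, and let $I\subset[-1,1]$ be a compact interval containing $0$. We consider
\begin{equation}\label{general}
-\eps^2\Delta u=f(x,u),\qquad u\colon\Omega\to I,\qquad\text{where } f(\cdot,0)=0.
\end{equation}

\begin{theorem}\label{upper}
Let $(M,g)$ be real-analytic, let $f$ be real-analytic near $\overline\Omega\times I$, let $K\subset\Omega$ be compact and let $\eta,\gamma\in(0,1]$. There is $C$, depending only on these data, with the following property. If $\eps\in(0,1]$, $u$ solves \eqref{general} and $u\not\equiv0$ on $K$, then
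\begin{equation}\label{upper.eq}
\HH^{n-1}(\{u=t\}\cap K)\le\frac{C}{\eps}\Vol(\{|u-t|<\eta\})+C\log\frac{\sup_\Omega|u|}{\sup_K|u|}
\end{equation}
for $t=0$ and, more generally, for every $t\in I$ such that $|f(\cdot,t)|\ge\gamma|t|$ in $\Omega$.
\end{theorem}

On a closed manifold we may take $K=\Omega=M$. The last term then vanishes, and the nodal set of every nontrivial solution has measure at most $C/\eps$. For the Allen--Cahn equation this bound holds for all levels at once.

\begin{corollary}\label{levels}
Under the assumptions of Theorem \ref{main}, every nonconstant solution satisfies
$$
\sup_{t\in\R}\HH^{n-1}(\{u=t\})\le C/\eps .
$$
\end{corollary}

\begin{remark}
The order $1/\eps$ is attained by periodic one-dimensional solutions on flat tori. For $f$ linear in $u$, Theorem \ref{upper} gives back the upper bounds of \cite{DF,Jin}. By the examples in \cite{OA2}, it therefore cannot hold for all smooth metrics. It also covers uniformly bounded solutions of $-\eps^2\Delta u+V(x)u=\pm u^3$, with $V$ analytic and of any sign. Finally, taking $\eps=1/R$, it shows that every nonconstant entire solution $u\colon\R^n\to[-1,1]$ of $\Delta u=W'(u)$, with $W$ analytic, satisfies
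$$
\HH^{n-1}(\{u=0\}\cap B_R)\le C(n,W)\int_{B_{2R}}W(u)+o(R^{n-1})\quad\text{as }R\to\infty.
$$
\end{remark}

The main difficulty comes from regions, much wider than $\eps$, in which $u$ is exponentially small. To control how fast a solution can decay on entering such a region we prove the next result. It requires neither analyticity nor a sign condition.

\begin{theorem}\label{three}
Let $(M,g)$ be smooth and $K\subset M$ compact. There is $r_0>0$ such that, for every $\theta\in(0,1/2]$ and $\Lambda\ge1$, there are $\sigma\in(0,1)$ and $C$ with the following property. Let $x\in K$, $0<r\le r_0$, $\eps>0$, and suppose that $u\in C^2(\overline{B_{2r}(x)})$ and $\lambda\in C^1(\overline{B_{2r}(x)})$ satisfy
\begin{equation}\label{ineq}
|\eps^2\Delta u+\lambda u|\le\Lambda u^2,\qquad |u|\le1,\qquad|\lambda|+|\nabla\lambda|\le\Lambda .
\end{equation}
Then
\begin{equation}\label{three.eq}
\sup_{B_r(x)}|u|\le e^{C(1+r/\eps)}\Big(\sup_{B_{\theta r}(x)}|u|\Big)^{\sigma}\Big(\sup_{B_{2r}(x)}|u|\Big)^{1-\sigma}.
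\end{equation}
\end{theorem}

\begin{remark}
The exponent $r/\eps$ is the one of the Helmholtz equation. Treating the quadratic term as a bounded potential would give $(r/\eps)^{4/3}$. We avoid this loss with a Carleman weight built around a point selected by the solution. Its convexity is concentrated in a layer of width comparable to $\eps$, inside of which the quadratic term decays exponentially. Adapting the weight to the solution is an idea of Wolff \cite{Wolff}, and adapting its convexity to the size of the perturbation is done by Koch and Tataru \cite{KT}.

The second ingredient of Theorem \ref{upper} is that smallness improves analyticity. Where $|u|\le a$, the solution extends holomorphically as an eigenfunction would, up to the scale $\eps\log(e/a)$. At every point there is a largest radius $\rho$ at which this applies. At exactly that radius, Theorem \ref{three} bounds the doubling exponent by $C\rho/\eps$. The nodal set then has measure at most $C\rho^n/\eps$ in a ball of radius comparable to $\rho$, and these estimates can be summed without loss.
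\end{remark}

\medskip
\noindent\textbf{Structure of the paper.} Section \ref{s2} fixes the notation and records two facts on zero sets. Theorem \ref{three} is proved in Section \ref{s3}, and the holomorphic extension is constructed in Section \ref{s4}. In Section \ref{s5} we combine them to obtain Theorem \ref{upper}, Corollary \ref{levels} and the upper bound in Theorem \ref{main}. Section \ref{s6} contains the lower bound and the proof of Corollary \ref{minmax}.

\section{Preliminaries}\label{s2}
In this section we fix the geometric setting and state the results on zero sets that will be needed later.

Let $K\subset\Omega\subset M$ be as in the Introduction, with $K=\Omega=M$ in the statements about closed manifolds. Choose a compact connected set $K'$ with $K\subset K'\subset\Omega$. Fix $r_0\in(0,1]$ so small that the balls $B_{4r_0}(x)$, $x\in K'$, lie in a compact subset of $\Omega$ on which the injectivity radius exceeds $10r_0$. For $y\in B_{4r_0}(x)$ the function $\dist(\cdot,y)^2$ is then smooth in $B_{4r_0}(x)$, with derivatives of each order bounded uniformly in $x$ and $y$. In normal coordinates on these balls the metric is uniformly comparable to the Euclidean one. We write
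$$
m(x,r)=\sup_{B_r(x)}|u|.
$$
The letters $c,C$ denote positive constants that may depend on the fixed data, but never on $\eps$, on $u$ or on the centre of the ball under consideration.

If $f$ is smooth and $u$ solves \eqref{general}, Taylor's formula gives \eqref{ineq} with $\lambda=\partial_uf(\cdot,0)$ and $\Lambda$ depending only on $f$. Interior elliptic estimates on balls of radius $r_0\eps$ give, for $\eps\le1$,
\begin{equation}\label{derivatives}
|\nabla^ku|\le C_k\eps^{-k}\quad\text{in }B_{2r_0}(x),\quad x\in K',\ k\geq1.
\end{equation}

The following lemma goes back to \cite{DF}. We include a short proof.

\begin{lemma}\label{zeros}
Let $F$ be holomorphic in the unit ball of $\CC^n$, with $|F|\le1$ and $F(0)\ne0$. Then
$$
\HH^{n-1}(\{y\in\R^n\colon |y|<1/8,\ F(y)=0\})\le C(n)\log\frac1{|F(0)|}.
$$
\end{lemma}
\begin{proof}
Let $v=-\log|F|\geq0$ and let $Z$ be the set to be measured. For a real unit vector $e$, the function $\zeta\mapsto v(\zeta e)$ on the unit disc is the sum of a nonnegative harmonic function and of Green functions $G(\cdot,\zeta_j)$. Each of these terms $h$ satisfies $\int_{-1/4}^{1/4}h\le Ch(0)$. If $h$ has no pole in $\{|\zeta|\le1/2\}$, this is Harnack's inequality. Otherwise the integral is bounded and $h(0)\ge\log2$. Summing, and integrating in polar coordinates, we find
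$$
\int_{\{y\in\R^n\colon|y|<1/4\}}v\le Cv(0).
$$
For real $|y|<1/4$, Jensen's formula bounds the number of zeros of $\zeta\mapsto F(y+\zeta e_i)$ in $\{|\zeta|\le3/8\}$ by $v(y)/\log2$. These zeros include all points of $Z$ on the line $y+\R e_i$. A line that meets $Z$ meets $\{|y|<1/4\}$ in a segment of length at least $1/4$. By Fubini's theorem,
$$
\int_{e_i^\perp}\#\big(Z\cap(y'+\R e_i)\big)\,\mathrm{d}y'\le Cv(0),\qquad i=1,\dots,n.
$$
The set $Z$ is countably $(n-1)$-rectifiable, since $F$ is analytic and not identically zero. By the area formula, the sum of these $n$ integrals is at least $\HH^{n-1}(Z)$.
\end{proof}

For the lower bound we use Logunov's solution of Nadirashvili's conjecture. This is \cite[Theorem 1.2]{Log2}, in the scaled form established in Sections 6 and 7 of that paper.

\begin{theorem}[Logunov]\label{logunov}
Let $O$ be a point of a smooth Riemannian manifold of dimension $k\ge3$. There are $c,R_0>0$ such that, for every geodesic ball $B_r(P)\subset B_{R_0}(O)$ and every harmonic function $v$ on $B_r(P)$ with $v(P)=0$,
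$$
\HH^{k-1}(\{v=0\}\cap B_r(P))\ge c\,r^{k-1}.
$$
\end{theorem}

\section{The three-ball inequality}\label{s3}
We prove Theorem \ref{three} for all centres $x\in K'$, with the radius $r_0$ of Section \ref{s2}. The argument is split into two lemmata, both stated after a dilation.

Let $r\le r_0$ and $R\ge8/\theta$, and replace $g$ by $(R/r)^2g$. Until the end of the proof of Lemma \ref{propagation}, all balls, derivatives and integrals refer to the new metric, and $B_s=B_s(x)$. Constants may depend on $\theta$ and $\Lambda$, but not on $r$ or $R$. We assume that
\begin{equation}\label{lambda}
|\lambda|\le\Lambda,\qquad|\nabla\lambda|\le\Lambda/R\quad\text{in }B_{2R}.
\end{equation}
Let $d=\dist(\cdot,x)$. Given a point $y_*$ with $R_*:=d(y_*)\in[\theta R,3R/2]$, put
$$
d_*=\dist(\cdot,y_*),\qquad U=\{\theta R/4<d<R_*+2\}.
$$
After the dilation, the $k$-th derivatives of $d^2$ and $d_*^2$ are bounded by $CR^{2-k}$ for $1\le k\le 4$. Hence, in $U$,
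\begin{equation}\label{geometry}
|\nabla^kd|\le\frac CR,\quad|\nabla^k(d_*^2)|\le C\quad(k=2,3,4),\qquad\int_{U}(1+d_*^2)^{-n}\le C.
\end{equation}
For parameters $A,T\ge1$ we define the functions of $d$
$$
\mu=\frac1R+\frac1{1+(d-R_*)^2},\qquad
\tau=T\exp\Big(A\int_d^{R_*+2}\mu\Big),\qquad h=\int_d^{R_*}\tau,
$$
and the weight
\begin{equation}\label{weight}
\Psi=h-\frac n2\log(1+d_*^2).
\end{equation}
Since $\int_0^{R_*+2}\mu\le2+\pi$, we have
\begin{equation}\label{tau}
T\le\tau\le Te^{(2+\pi)A}\quad\text{in }U.
\end{equation}
The logarithmic term in \eqref{weight} will make the integral of $e^{2\Psi}$ over the outer layer of $U$ bounded independently of $R$.

\begin{lemma}\label{carleman}
There are $A$ and $T_0$, independent of $R$ and $y_*$, such that for all $T\ge T_0$ and $\phi\in C_c^2(U)$
$$
T^3\int\mu\, e^{2\Psi}\phi^2\le\int e^{2\Psi}(\Delta\phi+\lambda\phi)^2.
$$
\end{lemma}
\begin{proof}
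We have $h'=-\tau$, $h''=A\mu\tau$, $\mu\le2$ and $|\mu'|+|\mu''|\le C\mu$. By \eqref{geometry}, the derivatives of $\log(1+d_*^2)$ of orders two, three and four are bounded by $C/(1+d_*^2)$. This is at most $C\mu$, because $d_*\ge|d-R_*|$. Therefore
\begin{equation}\label{psi}
\begin{gathered}
|\nabla\Psi+\tau\nabla d|\le n,\qquad
|\nabla^2\Psi-A\mu\tau\,\nabla d\otimes\nabla d|\le C_0\mu\tau,\\
|\Delta^2\Psi|+|\Delta(\mu\tau)|\le C_A\mu\tau .
\end{gathered}
\end{equation}
Here $C_0$ is independent of $A$ and $T$, and $C_A$ denotes constants that may depend on $A$ but not on $T$.

Let $v=e^\Psi\phi$ and $Q=|\nabla\Psi|^2+\lambda$. Then $e^\Psi(\Delta+\lambda)\phi=\mathcal Sv+\mathcal Av$, where
$$
\mathcal Sv=\Delta v+Qv,\qquad\mathcal Av=-2\langle\nabla\Psi,\nabla v\rangle-v\Delta\Psi.
$$
Integration by parts gives
\begin{align*}
2\int\mathcal Sv\,\mathcal Av={}&4\int\nabla^2\Psi(\nabla v,\nabla v)\\
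&+\int\big(4\nabla^2\Psi(\nabla\Psi,\nabla\Psi)+2\langle\nabla\lambda,\nabla\Psi\rangle-\Delta^2\Psi\big)v^2 .
\end{align*}
Take $T\ge2n+\Lambda$. Then $|\langle\nabla\Psi,\nabla d\rangle|\ge\tau/2$, $|\nabla\Psi|\le2\tau$ and $Q\le5\tau^2$. Using \eqref{psi} and $|\nabla\lambda|\le\Lambda\mu$, we obtain
$$
2\int\mathcal Sv\,\mathcal Av\ge-4C_0\int\mu\tau|\nabla v|^2+\int\big((A-16C_0)\mu\tau^3-C_A\mu\tau\big)v^2.
$$
One more integration by parts, followed by Young's inequality, controls the gradient term:
\begin{align*}
4C_0\int\mu\tau|\nabla v|^2&=4C_0\int\Big(-\mu\tau\, v\,\mathcal Sv+\big(\mu\tau Q+\tfrac12\Delta(\mu\tau)\big)v^2\Big)\\
&\le\int(\mathcal Sv)^2+\int\big(20C_0\mu\tau^3+C_A\mu\tau^2\big)v^2.
\end{align*}
It follows that
$$
\int(\mathcal Sv+\mathcal Av)^2\ge\int\big((A-36C_0)\mu\tau^3-C_A\mu\tau^2\big)v^2.
$$
We choose $A=36C_0+2$ and then $T_0\ge C_A+2n+\Lambda$. Since $\tau\ge T$, the lemma follows.
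\end{proof}

\begin{lemma}\label{propagation}
Let $u\in C^2(\overline{B_{2R}})$ satisfy $|u|\le1$ and $|\Delta u+\lambda u|\le\Lambda u^2$. If
\begin{equation}\label{outer}
0<\sup_{B_{2R}}|u|\le e^{R/2}\sup_{B_R}|u|,
\end{equation}
then $\sup_{B_R}|u|\le e^{CR}\sup_{B_{\theta R}}|u|$.
\end{lemma}
\begin{proof}
Let $y_*$ be a maximum point of $|u|e^{-d}$ in $\overline{B_{2R}}$. Set $a=|u(y_*)|\le1$ and $R_*=d(y_*)$. Then
\begin{equation}\label{envelope}
|u|\le a\,e^{d-R_*}\quad\text{in }B_{2R}.
\end{equation}
In particular $\sup_{B_R}|u|\le ae^{R-R_*}$, which together with \eqref{outer} forces $R_*\le3R/2$. It is enough to prove
\begin{equation}\label{goal}
a\le e^{CR}\sup_{B_{\theta R}}|u|.
\end{equation}
This is clear if $R_*<\theta R$. Otherwise we use the weight \eqref{weight} associated with $y_*$, with $A$ as in Lemma \ref{carleman} and $T\geq T_0$ to be chosen. The constants below do not depend on $T$.

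Let $\chi=\chi(d)$ be a cut-off function with compact support in $U$, equal to one on $\{\theta R/2\le d\le R_*+1\}$, and with uniformly bounded $C^2$ norm. Its derivatives are supported in the two shells
$$
U_1=U\cap\{d\le\theta R/2\},\qquad U_2=U\cap\{d\ge R_*+1\}.
$$
Since $e^{2s}(1+s^2)\le5e^4$ for $s\le2$, inequality \eqref{envelope} gives $u^2\le C\mu$ in $U$. Hence
$$
\big((\Delta+\lambda)(\chi u)\big)^2\le C\mu\chi^2u^2+C(u^2+|\nabla u|^2)\mathbf 1_{U_1\cup U_2}.
$$
We apply Lemma \ref{carleman} to $\chi u$. For $T$ large the first term is absorbed, and
\begin{equation}\label{absorbed}
T^3\int\mu\,e^{2\Psi}\chi^2u^2\le C\int_{U_1\cup U_2}e^{2\Psi}(u^2+|\nabla u|^2).
\end{equation}

As $|\Delta u|\le2\Lambda|u|$, interior estimates give $|\nabla u(y)|\le C\sup_{B_1(y)}|u|$ for $y\in U$. By \eqref{envelope}, $|u|+|\nabla u|\le Ca$ in $U$. In $U_2$ we have $h\le0$, so \eqref{geometry} shows that the integral over $U_2$ is at most $Ca^2$. In $U_1$ we have $|u|+|\nabla u|\le C\sup_{B_{\theta R}}|u|$, and $h\le CTR$ by \eqref{tau}.

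For the left-hand side, the gradient bound yields $c_1\in(0,1/2]$ such that $|u|\ge a/2$ in $B_{2c_1}(y_*)$. Let $y_1$ be the point at distance $c_1$ from $y_*$ on the minimizing geodesic from $x$ to $y_*$. In $B_{c_1}(y_1)$ we have $R_*-1\le d\le R_*$ and $d_*\le 2c_1$. Thus $\chi=1$, $\mu\ge1/2$, $e^{2\Psi}\ge2^{-n}$ and $|u|\geq a/2$ in this ball. Now \eqref{absorbed} becomes
$$
cT^3a^2\le Ca^2+Ce^{CTR}\sup_{B_{\theta R}}u^2.
$$
Fixing $T$ so large that $cT^3\ge2C$, we obtain \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{three}]
We return to the metric $g$ and may assume that $m(x,r)>0$. Let
$$
R=\max\Big\{\frac8\theta,\ \frac r\eps,\ 2\log\frac{m(x,2r)}{m(x,r)}\Big\},\qquad\beta=\Big(\frac r{R\eps}\Big)^2\le1.
$$
In the metric $(R/r)^2g$, inequality \eqref{ineq} reads $|\Delta u+\beta\lambda u|\le\beta\Lambda u^2$. The function $\beta\lambda$ satisfies \eqref{lambda} because $r\le1$, and \eqref{outer} holds by the choice of $R$. Lemma \ref{propagation} gives $m(x,\theta r)>0$ and
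$$
\log\frac{m(x,r)}{m(x,\theta r)}\le C\Big(1+\frac r\eps+\log\frac{m(x,2r)}{m(x,r)}\Big).
$$
This implies \eqref{three.eq} with $\sigma=1/(1+C)$.
\end{proof}

A chain of balls, as in \cite{DF}, turns this into a global estimate. For a solution of \eqref{general} with $u\not\equiv0$ on $K$, we set
$$
\NN=\log\frac{\sup_\Omega|u|}{\sup_K|u|}.
$$

\begin{corollary}\label{global}
For every $r\in(0,r_0]$ there is $C_r$ such that, for all $\eps\le1$ and $x\in K'$,
$$
m(x,r)\ge e^{-C_r(\eps^{-1}+\NN)}\sup_\Omega|u| .
$$
\end{corollary}
\begin{proof}
Let $Y(x)=\log(\sup_\Omega|u|/m(x,r/2))\in[0,\infty]$. If $x,x'\in K'$ and $\dist(x,x')\le r/2$, then $m(x',r/2)\le m(x,r)$. So \eqref{three.eq} with $\theta=1/2$ gives $\sigma Y(x)\le Y(x')+C/\eps$. At a maximum point of $|u|$ in $K$ we have $Y\le\NN$. Since $K'$ is compact and connected, every point of $K'$ can be reached from there in a number of such steps that is bounded in terms of $r$ and $K'$.
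\end{proof}

\section{Holomorphic extension where the solution is small}\label{s4}
In this section and the next, $g$ and $f$ are real-analytic. We show that a solution of size $a$ extends to the complex domain at all scales up to $\eps\log(e/a)$. We remove the large parameter by adding variables, as Lin \cite{Lin} does for eigenfunctions. We then use the parameter trick of \cite{Ang,EPS}, with a complex translation parameter.

The exponential map is jointly analytic in its two arguments. By compactness, we can therefore decrease $r_0$ and increase $\Lambda$ so that the following holds in normal coordinates at any $x\in K$. The coefficients of $\Delta=g^{ij}\partial_{ij}+b^i\partial_i$ extend holomorphically to $\{z\in\CC^n\colon|z|<2r_0\}$ and are bounded there by $\Lambda$. The function $f$ extends holomorphically to
$$
\{|z|<2r_0\}\times\{s\in\CC\colon\dist(s,I)<r_0\},
$$
where $f(z,s)=\lambda(z)s+f_2(z,s)$ with
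\begin{equation}\label{f2}
|\lambda|\le\Lambda,\qquad|f_2|\le\Lambda|s|^2,\qquad|\partial_sf_2|\le\Lambda|s|.
\end{equation}
Solutions of \eqref{general} are real-analytic \cite{Mor}. Only this qualitative fact will be used.

\begin{proposition}\label{extension}
There are $\kappa\in(0,r_0]$ and $\delta\in(0,1)$ with the following property. Let $u$ solve \eqref{general}, let $x\in K$, $0<r\le r_0$ and $a=m(x,r)>0$. If
\begin{equation}\label{admissible}
r\le\kappa\,\eps\log(e/a),
\end{equation}
then, in normal coordinates at $x$, the function $u$ has a holomorphic extension to $\{|z|<\delta r\}$ which is bounded by $2ae^{r/\eps}$.
\end{proposition}
\begin{proof}
Let $\ell=r/\eps$ and $q=\log(e/a)\ge1$. We take $\kappa\le1/4$. Then $\ell\le\kappa q$ implies
\begin{equation}\label{small}
ae^{2\ell}\le e^{1-q/2}\le2,\qquad\ell^2ae^{2\ell}\le\kappa^2q^2e^{1-q/2}\le6\kappa^2.
\end{equation}
The constants $C$ in this proof do not depend on $\kappa$, $r$, $\ell$ or $a$.

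\emph{Step 1: an equation with bounded coefficients.} For $X=(y,t_1,t_2)$ in the unit ball of $\R^{n+2}$, set
$$
\xi=e^{\ell(t_1-1+it_2)},\qquad w(X)=a^{-1}\xi\,u(ry).
$$
Thus $e^{-2\ell}\le|\xi|\le1$ and $|w|\le1$. The operator
$$
\LL=g^{ij}(ry)\partial_{ij}+rb^i(ry)\partial_i+(2\Lambda+\lambda(ry))\partial_{t_1}^2+2\Lambda\,\partial_{t_2}^2
$$
is uniformly elliptic and has real, uniformly Lipschitz coefficients. Since $\partial_{t_1}^2\xi=\ell^2\xi=-\partial_{t_2}^2\xi$, the linear part of $f$ cancels and
$$
\LL w=F(X,w),\qquad F(X,\zeta)=-\ell^2a^{-1}\xi\,f_2(ry,a\zeta/\xi).
$$
The function $F$ is holomorphic in $(y,\zeta)$ for $|y|<2$ and $\dist(a\zeta/\xi,I)<r_0$. On this set, \eqref{f2} and \eqref{small} give
\begin{equation}\label{F}
|F|\le6\Lambda\kappa^2|\zeta|^2,\qquad|\partial_\zeta F|\le6\Lambda\kappa^2|\zeta|.
\end{equation}

Let $\mathbb B=\{|X|<1/2\}$ and $p=n+3$. Let $\mathcal X=W^{2,p}(\mathbb B)\cap W_0^{1,p}(\mathbb B)$, with complex-valued functions and the $W^{2,p}$ norm. By the $L^p$ theory and the Alexandrov maximum principle \cite[Chapter 9]{GT}, we have $\|w\|_{W^{2,p}(\mathbb B)}\le C$, and $\LL\colon\mathcal X\to L^p(\mathbb B)$ has an inverse of norm at most $C$. By the Sobolev embedding, we can fix $\beta\in(0,1]$ such that $|\omega|\le r_0/4$ whenever $\|\omega\|_{\mathcal X}\le\beta$. For such $\omega$ we have $|w+\omega|\le2$. Moreover, by \eqref{small}, the number
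$$
a(w+\omega)/\xi=u(ry)+a\omega/\xi
$$
is within distance $r_0/2$ of $I$.

\emph{Step 2: complex translations.} Fix $\chi\in C_c^\infty(\mathbb B)$ with $0\le\chi\le1$ and $\chi(0)=1$, and let
$$
\Phi_z(X)=(y+\chi(X)z,\,t_1,\,t_2).
$$
For small $z\in\R^n$ this is a diffeomorphism of $\mathbb B$, equal to the identity near $\partial\mathbb B$. Define $\LL_z$ by $\LL_z(v\circ\Phi_z)=(\LL v)\circ\Phi_z$. Its coefficients are polynomials in the coefficients of $\LL$ evaluated at $y+\chi z$, in the entries of the matrix $(D\Phi_z)^{-1}$, and in the first derivatives of these entries. Hence $\LL_z$ is defined and holomorphic for $z$ in a fixed ball about the origin of $\CC^n$, and
$$
\|\LL_z-\LL\|_{W^{2,p}\to L^p}\le C|z|.
$$
On the closed ball of radius $\beta$ in $\mathcal X$, consider the map
$$
\mathcal T_z\omega=\LL^{-1}\big[(\LL-\LL_z)(w+\omega)+F(\Phi_z,w+\omega)-F(\cdot,w)\big].
$$
It is well defined by Step 1, since $\Phi_z$ does not change $\xi$. By \eqref{F}, both $\|\mathcal T_z0\|_{\mathcal X}$ and the Lipschitz constant of $\mathcal T_z$ are at most $C(|z|+\kappa^2)$. We fix $\delta$ and $\kappa\le r_0$ so small that $C(\delta+\kappa^2)\le\beta/2$. For $|z|<\delta$, the map $\mathcal T_z$ is then a contraction of this ball into itself. Its fixed point $\omega_z$ is the uniform limit of the iterates $\mathcal T_z^k0$, so it depends holomorphically on $z$.

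\emph{Step 3: conclusion.} For small real $z$, the function $w\circ\Phi_z-w$ belongs to $\mathcal X$, and its norm tends to zero as $z\to0$. Since $\LL_z(w\circ\Phi_z)=F(\Phi_z,w\circ\Phi_z)$, it is a fixed point of $\mathcal T_z$. So it equals $\omega_z$ for real $z$ near the origin. Evaluating at $X=0$, we see that the holomorphic function
$$
z\mapsto ae^{\ell}\big(w(0)+\omega_z(0)\big),\qquad|z|<\delta,
$$
coincides with $u(rz)$ for real $z$ near the origin. By analyticity the two agree for all real $|z|<\delta$. This function is bounded by $2ae^\ell$, as required.
\end{proof}

\section{The upper bound}\label{s5}
We now combine the two previous sections. Let $u$ and $t$ be as in Theorem \ref{upper}, let $\kappa$ and $\delta$ be given by Proposition \ref{extension}, and fix
$$
\theta=\delta/32.
$$
By Corollary \ref{global}, $m(x,r)>0$ for all $x\in K$ and $0<r\le r_0$.

\begin{definition}
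The \emph{linear scale} $\rho(x)$ of $u$ at $x\in K$ is the largest $r\in(0,r_0]$ such that
$$
r\le\kappa\,\eps\log\frac e{m(x,r)}.
$$
\end{definition}

The function $m(x,\cdot)$ is continuous, nondecreasing and at most one. Hence $\rho(x)$ is well defined, $\rho(x)\ge\kappa\eps$, and equality holds at $r=\rho(x)$ unless $\rho(x)=r_0$. We set
$$
D(x)=\begin{cases}
\rho(x)/\eps&\text{if }\rho(x)<r_0,\\
r_0/\eps+\NN&\text{if }\rho(x)=r_0.
\end{cases}
$$
Since $D(x)\ge\kappa$, additive constants can be absorbed into multiples of $D(x)$.

\begin{lemma}\label{local}
Let $x\in K$ satisfy $u(x)=t$, and let $\rho=\rho(x)$. Then
$$
\HH^{n-1}(\{u=t\}\cap B_{\theta\rho}(x))\le C\rho^{n-1}D(x).
$$
\end{lemma}
\begin{proof}
We first claim that
\begin{equation}\label{doubling}
m(x,\rho)\le e^{CD(x)}m(x,\theta\rho).
\end{equation}
If $\rho=r_0$, this follows from Corollary \ref{global} with $r=\theta r_0$. If $\rho<r_0$, the equality in the definition of $\rho$ and the bound $|u|\le1$ give
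$$
\log\frac{m(x,2\rho)}{m(x,\rho)}\le\log\frac e{m(x,\rho)}=\frac\rho{\kappa\eps},
$$
and \eqref{doubling} follows from Theorem \ref{three}.

Next, let $m_t=\sup_{B_{\theta\rho}(x)}|u-t|$. We claim that
\begin{equation}\label{level}
m(x,\theta\rho)\le Cm_t.
\end{equation}
There is nothing to prove if $t=0$. Otherwise $f(\cdot,t)$ has constant sign. Take $\phi\ge0$ smooth and supported in $B_{\theta\kappa\eps}(x)\subset B_{\theta\rho}(x)$, with $\int\phi=1$ and $\int|\Delta\phi|\le C\eps^{-2}$. Then
\begin{align*}
\gamma|t|\le\Big|\int f(\cdot,t)\phi\Big|&\le\Big|\int f(\cdot,u)\phi\Big|+Cm_t\\
&=\eps^2\Big|\int(u-t)\Delta\phi\Big|+Cm_t\le Cm_t,
\end{align*}
which gives \eqref{level}.

In normal coordinates at $x$, choose a real point $y_0$ with $|y_0|\le\theta\rho$ and $|u(y_0)-t|=m_t$. By Proposition \ref{extension}, and because $|t|=|u(x)|\le m(x,\rho)$, the function
$$
F(z)=\frac{u(y_0+\delta\rho z/2)-t}{3\,m(x,\rho)\,e^{\rho/\eps}}
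$$
is holomorphic and bounded by one in the unit ball of $\CC^n$. By \eqref{doubling} and \eqref{level}, $|F(0)|\ge e^{-CD(x)}$. Lemma \ref{zeros} bounds the measure of $\{u=t\}$ in $\{|y-y_0|<\delta\rho/16\}$ by $C\rho^{n-1}D(x)$. This ball contains $B_{\theta\rho}(x)$, since $\delta/16=2\theta$.
\end{proof}

\begin{lemma}\label{volume}
Under the assumptions of Lemma \ref{local},
$$
\Vol\big(\{|u-t|<\eta\}\cap B_{\theta\rho/5}(x)\big)\ge c\rho^n.
$$
\end{lemma}
\begin{proof}
If $m(x,\rho)<\eta/2$, then $|u-t|<\eta$ in all of $B_\rho(x)$. Otherwise $\rho\le\kappa\eps\log(2e/\eta)$, and \eqref{derivatives} gives $|\nabla u|\le C/\rho$ in $B_\rho(x)$. In both cases $|u-t|<\eta$ in a ball $B_{c\rho}(x)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
By Vitali's covering lemma there are points $x_i\in\{u=t\}\cap K$, with $\rho_i=\rho(x_i)$, such that the balls $B_{\theta\rho_i/5}(x_i)$ are disjoint and the balls $B_{\theta\rho_i}(x_i)$ cover $\{u=t\}\cap K$. By disjointness, at most $C$ indices have $\rho_i=r_0$. Lemmata \ref{local} and \ref{volume} give
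$$
\HH^{n-1}(\{u=t\}\cap K)\le\frac C\eps\sum_i\rho_i^n+C\NN\le\frac C\eps\Vol(\{|u-t|<\eta\})+C\NN,
$$
which is \eqref{upper.eq}.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{main}]
We apply Theorem \ref{upper} with $K=\Omega=M$, $f=-W'$, $t=0$ and $\eta=1/2$. By \eqref{W}, $W\ge c$ on $[-1/2,1/2]$. Therefore
$$
\HH^{n-1}(\{u=0\})\le\frac C\eps\Vol(\{|u|<1/2\})\le C\int_M\frac{W(u)}\eps\le CE_\eps(u).
$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{levels}]
By \eqref{W} there is $\gamma>0$ such that $|W'(t)|\ge\gamma|t|$ for $|t|\le1/2$, so Theorem \ref{upper} covers these levels. For $t\in[1/2,1]$, consider $v=(1-u)/2$. It is a nontrivial solution of \eqref{general} with $I=[0,1]$ and $f(s)=W'(1-2s)/2$. By \eqref{W} again, $|f(s)|\ge cs$ for $s\in[0,1/4]$. Hence Theorem \ref{upper} applies to $v$ at the level $(1-t)/2$, uniformly in $t$. The levels $t\in[-1,-1/2]$ are treated in the same way with $(1+u)/2$.
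\end{proof}

\section{The lower bound}\label{s6}
In this last section $(M,g)$ is closed, and $g$ and $W$ are only assumed to be smooth. We show that the energy is controlled by the volume of a neighbourhood of the nodal set of width comparable to $\eps$, and that this volume is controlled by the nodal measure.

We begin with the second point. The potential $W'(u)/u$ depends on the solution, so we must check that Theorem \ref{logunov} can be applied with a uniform constant.

\begin{lemma}\label{density}
There is $c>0$ such that, if $\eps\le1$, $u$ solves \eqref{AC} and $u(x)=0$, then
$$
\HH^{n-1}(\{u=0\}\cap B_{r_0\eps}(x))\ge c\,\eps^{n-1}.
$$
\end{lemma}
\begin{proof}
If not, there are $\eps_j$, $u_j$ and zeros $x_j$ of $u_j$ such that
$$
\alpha_j=\eps_j^{1-n}\HH^{n-1}(\{u_j=0\}\cap B_{r_0\eps_j}(x_j))\to0.
$$
Choose $s_j\to0^+$ with $\alpha_js_j^{1-n}\to0$. Take normal coordinates at $x_j$ and rescale so that the length $s_j\eps_j$ becomes one. On $\{|y|\le3\}$ we obtain metrics $g_j$ and functions, still called $u_j$, with
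$$
\Delta_{g_j}u_j+V_ju_j=0,\qquad V_j=-s_j^2\,W'(u_j)/u_j.
$$
The metrics $g_j$ converge smoothly to the Euclidean metric. Since $W'(s)/s$ is smooth, \eqref{derivatives} shows that $V_j\to0$ smoothly. For large $j$, the same linear equation has a solution $\phi_j$ equal to one on $\{|y|=3\}$, and $\phi_j\to1$ smoothly.

The quotient $v_j=u_j/\phi_j$ satisfies $\mathrm{div}_{g_j}(\phi_j^2\nabla v_j)=0$. As a function of $X=(y,t)\in\R^{n+1}$, it is therefore harmonic for the metric $G_j=g_j+\phi_j^4\,\mathrm dt^2$. Moreover,
\begin{equation}\label{contradiction}
v_j(0)=0,\qquad\HH^n(\{v_j=0\}\cap\{|X|<1\})\le C\alpha_js_j^{1-n}\to0.
\end{equation}

We now place these metrics inside a single smooth one. Let $P_j=2^{-j}e_1$ and $\varrho_j=2^{-j}/10$, so that the balls $\{|X-P_j|<2\varrho_j\}$ are disjoint. We identify metrics with their coefficient matrices. After passing to a subsequence of $(G_j,v_j)$ and relabelling it, we may assume that
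$$
\|G_j-\mathrm{Id}\|_{C^j(\{|X|\le2\})}\le\varrho_j^{\,j}.
$$
Let $\chi\in C_c^\infty(\{|X|<2\})$ satisfy $0\le\chi\le1$ and $\chi=1$ on $\{|X|\le1\}$. The series
$$
G(X)=\mathrm{Id}+\sum_{j\ge1}\big[\chi\,(G_j-\mathrm{Id})\big]\Big(\frac{X-P_j}{\varrho_j}\Big)
$$
converges in every $C^k$ and defines a smooth metric on $\R^{n+1}$. The function $v_j((X-P_j)/\varrho_j)$ vanishes at $P_j$ and is $G$-harmonic in $\{|X-P_j|<\varrho_j\}$. For large $j$, this set contains the geodesic ball of radius $\varrho_j/2$ about $P_j$. By \eqref{contradiction}, the zero set of the function in that ball has measure $o(\varrho_j^n)$. This contradicts Theorem \ref{logunov} for the metric $G$ at $O=0$.
\end{proof}

The next two lemmata rely on standard arguments. The first is a comparison in the manner of \cite{BCN}. For estimates like the second, see \cite{HT}. Fix $b\in(0,1)$ such that $W''>0$ on $\{b\le|s|\le1\}$.

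\begin{lemma}\label{near}
There is $L$ such that, if $u$ is a nonconstant solution of \eqref{AC} and $|u(x)|\le b$, then $\dist(x,\{u=0\})\le L\eps$.
\end{lemma}
\begin{proof}
Suppose that $u$ has no zero in $\overline{B_R(x)}$, where $R\le r_0$. Assume that $u>0$ there, the other case being analogous. Let $s=1-\dist(\cdot,x)^2/R^2$ and $\psi=s^2$. In $B_R(x)$,
$$
R^2\Delta\psi\ge8(1-s)-Cs\ge-C'\psi.
$$
The quotient $u/\psi$ attains its minimum $\beta$ at an interior point $y$. We have $0<u(y)\le\beta\le u(x)\le b$, so \eqref{W} gives $W'(u(y))\le-c\,u(y)$. Since $u-\beta\psi$ has a minimum at $y$,
$$
-c\,u(y)\ge\eps^2\Delta u(y)\ge\eps^2\beta\Delta\psi(y)\ge-C'\eps^2R^{-2}u(y).
$$
Thus $R\le C\eps$, which proves that $\min\{r_0,\dist(x,\{u=0\})\}\le C\eps$.

Finally, the nodal set is not empty. Otherwise $W'(u)$, and hence $\Delta u$, would not change sign, and $u$ would be constant. So the distance is at most the diameter of $M$, and the lemma follows.
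\end{proof}

\begin{lemma}\label{energy}
If $\eps\le1$, every solution of \eqref{AC} satisfies $E_\eps(u)\le C\eps^{-1}\Vol(\{|u|<b\})$.
\end{lemma}
\begin{proof}
Multiplying \eqref{AC} by $W'(u)$ and integrating, we get
$$
\int_M\eps^2W''(u)|\nabla u|^2+W'(u)^2=0.
$$
On $\{b\le|s|\le1\}$ we have $W''\ge c$ and $W\le C(W')^2$. Hence
$$
\int_{\{|u|\ge b\}}\eps^2|\nabla u|^2+W(u)\le C\int_{\{|u|<b\}}\eps^2|\nabla u|^2.
$$
The claim follows, because $\eps^2|\nabla u|^2+W(u)\le C$ everywhere by \eqref{derivatives}.
\end{proof}

\begin{proof}[Conclusion of the proof of Theorem \ref{main}]
Let $x_1,\dots,x_N$ be a maximal $2r_0\eps$-separated subset of $\{u=0\}$. By Lemma \ref{near}, the balls $B_{(L+2)\eps}(x_i)$ cover $\{|u|<b\}$. Lemma \ref{energy} then gives $E_\eps(u)\le CN\eps^{n-1}$. The balls $B_{r_0\eps}(x_i)$ are disjoint, so Lemma \ref{density} gives $\HH^{n-1}(\{u=0\})\ge cN\eps^{n-1}$. This proves the first inequality in \eqref{main.eq}.
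\end{proof}

\begin{proof}[Proof of Corollary \ref{minmax}]
By \cite[Theorems 3 and 4]{GG}, the value $c_\eps(p)$ is the energy of a solution when $\eps$ is small, and
$$
C^{-1}p^{1/n}\le\liminf_{\eps\to0}c_\eps(p)\le\limsup_{\eps\to0}c_\eps(p)\le Cp^{1/n},
$$
with $C$ independent of $p$. The constant solutions have energy $0$ or $W(0)\Vol(M)/\eps$. For small $\eps$, the solutions at level $c_\eps(p)$ are therefore nonconstant, and Theorem \ref{main} applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ang}
S.~B. Angenent.
\newblock Nonlinear analytic semiflows.
\newblock {\em Proc. Roy. Soc. Edinburgh Sect. A}, 115:91--107, 1990.

\bibitem{BCN}
H.~Berestycki, L.~Caffarelli, and L.~Nirenberg.
\newblock Monotonicity for elliptic equations in unbounded {L}ipschitz domains.
\newblock {\em Comm. Pure Appl. Math.}, 50:1089--1111, 1997.

\bibitem{BK}
J.~Bourgain and C.~E. Kenig.
\newblock On localization in the continuous {A}nderson--{B}ernoulli model in higher dimension.
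\newblock {\em Invent. Math.}, 161:389--426, 2005.

\bibitem{DF}
H.~Donnelly and C.~Fefferman.
\newblock Nodal sets of eigenfunctions on {R}iemannian manifolds.
\newblock {\em Invent. Math.}, 93:161--183, 1988.

\bibitem{EPS}
J.~Escher, J.~Pr\"uss, and G.~Simonett.
\newblock A new approach to the regularity of solutions for parabolic equations.
\newblock In {\em Evolution equations}, Lecture Notes in Pure and Appl. Math. 234, pages 167--190. Dekker, 2003.

\bibitem{GG}
P.~Gaspar and M.~A.~M. Guaraco.
\newblock The {A}llen--{C}ahn equation on closed manifolds.
\newblock {\em Calc. Var. Partial Differential Equations}, 57:101, 2018. Theorem numbers refer to arXiv:1608.06575.

\bibitem{GT}
D.~Gilbarg and N.~S. Trudinger.
\newblock {\em Elliptic partial differential equations of second order}.
\newblock Springer, 2001.

\bibitem{HS}
R.~Hardt and L.~Simon.
\newblock Nodal sets for solutions of elliptic equations.
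\newblock {\em J. Differential Geom.}, 30:505--522, 1989.

\bibitem{HT}
J.~E. Hutchinson and Y.~Tonegawa.
\newblock Convergence of phase interfaces in the van der {W}aals--{C}ahn--{H}illiard theory.
\newblock {\em Calc. Var. Partial Differential Equations}, 10:49--84, 2000.

\bibitem{Jin}
L.~Jin.
\newblock Semiclassical {C}auchy estimates and applications.
\newblock {\em Trans. Amer. Math. Soc.}, 369:975--995, 2017.

\bibitem{KT}
H.~Koch and D.~Tataru.
\newblock Carleman estimates and unique continuation for second-order elliptic equations with nonsmooth coefficients.
\newblock {\em Comm. Pure Appl. Math.}, 54:339--360, 2001.

\bibitem{Ku1}
I.~Kukavica.
\newblock Level sets for the stationary {G}inzburg--{L}andau equation.
\newblock {\em Calc. Var. Partial Differential Equations}, 5:511--521, 1997.

\bibitem{Ku2}
I.~Kukavica.
\newblock Quantitative uniqueness and vortex degree estimates for solutions of the {G}inzburg--{L}andau equation.
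\newblock {\em Electron. J. Differential Equations}, 2000(61):1--15, 2000.

\bibitem{Lin}
F.-H. Lin.
\newblock Nodal sets of solutions of elliptic and parabolic equations.
\newblock {\em Comm. Pure Appl. Math.}, 44:287--308, 1991.

\bibitem{Log1}
A.~Logunov.
\newblock Nodal sets of {L}aplace eigenfunctions: polynomial upper estimates of the {H}ausdorff measure.
\newblock {\em Ann. of Math. (2)}, 187:221--239, 2018.

\bibitem{Log2}
A.~Logunov.
\newblock Nodal sets of {L}aplace eigenfunctions: proof of {N}adirashvili's conjecture and of the lower bound in {Y}au's conjecture.
\newblock {\em Ann. of Math. (2)}, 187:241--262, 2018.

\bibitem{Mes}
V.~Z. Meshkov.
\newblock On the possible rate of decay at infinity of solutions of second order partial differential equations.
\newblock {\em Math. USSR-Sb.}, 72:343--361, 1992.

\bibitem{Mor}
C.~B. Morrey, Jr.
\newblock On the analyticity of the solutions of analytic non-linear elliptic systems of partial differential equations. {I}.
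\newblock {\em Amer. J. Math.}, 80:198--218, 1958.

\bibitem{OA1}
OpenAI.
\newblock Sharp nodal length on smooth surfaces.
\newblock Preprint, github.com/openai/math, 2026.

\bibitem{OA2}
OpenAI.
\newblock Smooth counterexamples to {Y}au's nodal upper bound in dimensions three and four.
\newblock Preprint, github.com/openai/math, 2026.

\bibitem{Surf}
Sharp nodal length for bounded real potentials on surfaces.
\newblock Preprint, arXiv:2612.41436.

\bibitem{Wolff}
T.~H. Wolff.
\newblock A property of measures in $\R^N$ and an application to unique continuation.
\newblock {\em Geom. Funct. Anal.}, 2:225--284, 1992.

\bibitem{Yau}
S.-T. Yau.
\newblock Problem section.
\newblock In {\em Seminar on Differential Geometry}, Ann. of Math. Stud. 102, pages 669--706. Princeton Univ. Press, 1982.

\end{thebibliography}
\end{document}
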